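\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\ei}{\mathbin{\widehat{\otimes}_{\varepsilon}}}
\newcommand{\pp}{\mathbin{\widehat{\otimes}_{\pi}}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[The equation $X\simeq\LL(X)$]{Injective products on Banach spaces and the equation $X\simeq\LL(X)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
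\subjclass[2020]{Primary 46B03, 46B28; Secondary 46B26, 03E55}
\keywords{Spaces of operators, injective tensor product, copies of $c_0$, inaccessible cardinals}

\begin{abstract}
We address the question whether an infinite dimensional Banach space $X$ can be isomorphic to the space $\LL(X)$ of its bounded operators. We first prove that a Banach space which contains its own injective tensor square either has the Schur property or contains $c_0$. We deduce that if $\LL(X)$, or the space of compact operators on $X$, is isomorphic to a complemented subspace of $X$, then the density of $X$ is at least a strongly inaccessible cardinal. In particular, the answer is negative for every space of smaller density, and it is consistent with ZFC that it is negative for all spaces. With no restriction on the density, we prove that the answer is negative for spaces not containing $\ell_\infty$, and that the Banach--Mazur distance between $X$ and $\LL(X)$ is always greater than $1$.
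\end{abstract}

\maketitle

\section{Introduction}

By Cantor's theorem, a set with at least two elements is smaller than the set of its self-maps. This may fail when the maps have to preserve some structure. D.~Scott \cite{S} constructed nontrivial lattices isomorphic to their own spaces of continuous self-maps, and R.~G\"obel, D.~Herden and S.~Shelah \cite{GHS} constructed noncommutative rings isomorphic to the endomorphism rings of their additive groups. The corresponding question for Banach spaces is whether an infinite dimensional space $X$ can be isomorphic to $\LL(X)$. We regard this question as folklore. We cannot attribute it to a printed source, and we know of no earlier answer, even for separable or for reflexive spaces.

Under additional assumptions a negative answer is easy. If $X$ has an unconditional basis, then $\LL(X)$ contains $\ell_\infty$ and is not separable. If $X$ is reflexive and has the approximation property, then $\LL(X)$ is not reflexive \cite{H2}. In general, however, $\LL(X)$ need not be large. It is separable for the space of S.~A.~Argyros and R.~G.~Haydon \cite{AH}, on which every operator is a compact perturbation of a scalar, and a reflexive space with this property was recently constructed in \cite{P}.

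We answer the question negatively for every space whose density lies below all strongly inaccessible cardinals, and for every space, of any density, which does not contain $\ell_\infty$. One case is left undecided: we do not know whether, in the presence of an inaccessible cardinal, there can be an example of at least that density. Our results do show that the existence of an example cannot be proved in ZFC, provided that ZFC is consistent.

The paper is arranged as follows. In Section 2 we define \emph{injective products}. These are multiplications on $X$ which are bounded for the injective tensor norm and satisfy $\|xy\|\geq\|x\|\|y\|$. We observe that a complemented copy of $\LL(X)$ in $X$ yields such a product, as well as an embedding of $X^{**}$ into $X$. In Section 3 we show that repeated multiplication suppresses the small values of a functional faster than the distortion of the product accumulates. This is the main new step, and in Section 4 it leads to the following.

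\begin{theorem}\label{A}
A Banach space with an injective product either has the Schur property or contains $c_0$. In particular, this holds for every space $X$ such that $X\ei X$ is isomorphic to a subspace of $X$.
\end{theorem}

In Section 5 we study the copies of $c_0(\Gamma)$ in the fourth dual of $X$. Section 6 contains the proofs of our two results on spaces of operators.

\begin{theorem}\label{B}
Let $X$ be an infinite dimensional Banach space and let $\A$ be a closed subspace of $\LL(X)$ containing the finite rank operators. If $\A$ is isomorphic to a complemented subspace of $X$, then there is a strongly inaccessible cardinal $\kappa$ such that $X$ contains an isomorphic copy of every Banach space of density less than $\kappa$.
\end{theorem}

The almost isometric form of the question has a negative answer for all spaces.

\begin{theorem}\label{C}
Let $X$ be an infinite dimensional Banach space and let $\A$ be a closed subspace of $\LL(X)$ containing the finite rank operators. Then there is $D>1$ such that $\|u\|\|v\|\geq D$ whenever $u:\A\to X$ and $v:X\to\A$ are operators with $vu=I_{\A}$. In particular, the Banach--Mazur distance between $X$ and $\LL(X)$ is greater than $1$.
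\end{theorem}

The closest earlier results known to us concern the tensor powers of particular spaces. R.~M.~Causey, E.~Galego and C.~Samuel \cite{CGS} proved that the projective cube of $c_0$ does not embed into its projective square. Causey and S.~J.~Dilworth \cite{CD} distinguished all projective powers of $c_0$ and of the original Tsirelson space, using asymptotic structure and cotype. No such hypotheses are needed in Theorem \ref{A}. Multiplications bounded for the injective norm go back to N.~Th.~Varopoulos \cite{V}, and spaces carrying a product with $\|xy\|=\|x\|\|y\|$ are studied in \cite{BMR}. That the diagonal of an injective tensor product has better upper estimates than its factors is classical for the spaces $\ell_p$ (see \cite{H1}). The selection of blocks in Lemma \ref{descent} is a variant of the usual proof that $C(K)$ is $c_0$-saturated for countable $K$ (see \cite{PS}).

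\section{The definition of an injective product}

We begin by fixing the terminology.

\begin{notation}
The scalar field $\K$ is $\mathbb{R}$ or $\mathbb{C}$, and $\N=\{1,2,\ldots\}$. We write $B_X$ for the closed unit ball of $X$ and $X^{(4)}$ for its fourth dual. We say that $X$ contains $Y$, or that $Y$ embeds into $X$, if $Y$ is isomorphic to a subspace of $X$. An \emph{$M$-embedding} is a linear map $u$ with $\|x\|\leq\|ux\|\leq M\|x\|$ for all $x$. The second adjoint of an $M$-embedding is an $M$-embedding. A space has the Schur property if it contains no normalized weakly null sequence.

We denote by $X\pp Y$ the projective tensor product, and by $X\ei Y$ the completion of $X\otimes Y$ under the norm
\[
\Big\|\sum_i x_i\otimes y_i\Big\|_\varepsilon=\sup\Big\{\Big|\sum_i f(x_i)g(y_i)\Big|:\ f\in B_{X^*},\ g\in B_{Y^*}\Big\}.
\]
The injective tensor product of an $M$-embedding and an $N$-embedding is an $MN$-embedding. The space $X^*\ei X$ is isometric to the closure of the finite rank operators in $\LL(X)$, and $X^*\ei Y^*$ is isometric to a subspace of $(X\pp Y)^*$. We refer to \cite{Ry} for these facts.

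A cardinal $\kappa$ is \emph{strongly inaccessible} if it is uncountable, regular, and $2^\lambda<\kappa$ for all $\lambda<\kappa$.
\end{notation}

\begin{definition}
An \emph{injective product} with constant $C$ on a Banach space $X$ is a bilinear map $(x,y)\mapsto xy$ from $X\times X$ to $X$ such that:
\begin{enumerate}
\item $\|xy\|\geq\|x\|\|y\|$ for all $x,y\in X$;
\item $\|\sum_i x_iy_i\|\leq C\|\sum_i x_i\otimes y_i\|_\varepsilon$ for all finite families $(x_i)$, $(y_i)$ in $X$.
\end{enumerate}
The product is not required to be associative.
\end{definition}

If $u:X\ei X\to X$ is a $C$-embedding, then $xy=u(x\otimes y)$ is an injective product with constant $C$. For instance, $c_0$ and $C[0,1]$ have injective products.

\subsection{Products arising from spaces of operators}

\begin{proposition}\label{ops}
Let $X\neq\{0\}$ and let $\A$ be a closed subspace of $\LL(X)$ containing the finite rank operators. Suppose that $u:\A\to X$ and $v:X\to\A$ satisfy $vu=I_\A$ and $\|u\|\|v\|\leq D$. Then both $X^{**}$ and $X\ei X$ admit $D^2$-embeddings into $X$.
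\end{proposition}

\begin{proof}
After rescaling we have $\|v\|=1$, so that $u$ is a $D$-embedding. Choose $x_0\in X$ and $f_0\in X^*$ of norm one with $f_0(x_0)=1$. Define $j:X^*\to X$ and $q:X\to X^*$ by
\[
j(f)=u(f\otimes x_0),\qquad q(x)=f_0\circ v(x),
\]
where $f\otimes x_0$ is the operator $x\mapsto f(x)x_0$. Then $qj=I_{X^*}$, $\|q\|\leq1$ and $\|j\|\leq D$. Hence $j$ is a $D$-embedding. Since $j^*q^*=I_{X^{**}}$, the map $Dq^*:X^{**}\to X^*$ is a $D$-embedding too, and $j\circ Dq^*$ is a $D^2$-embedding of $X^{**}$ into $X$.

The restriction of $Dq^*$ to $X$ is a $D$-embedding of $X$ into $X^*$. It induces a $D$-embedding of $X\ei X$ into $X^*\ei X\subset\A$, which we compose with $u$.
\end{proof}

\subsection{$c_0$-systems}

\begin{definition}
Let $M\geq1$. A set $A\subset X$ is an \emph{$M$-system} if
\[
\max_{x\in F}|a_x|\leq\Big\|\sum_{x\in F}a_xx\Big\|\leq M\max_{x\in F}|a_x|
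\]
for all nonempty finite $F\subset A$ and all scalars $(a_x)_{x\in F}$.
\end{definition}

Thus $X$ contains $c_0(\lambda)$ if and only if it has an $M$-system of cardinality $\lambda$ for some $M$. The upper estimate is equivalent to the condition that $\sum_{x\in A}|f(x)|\leq M$ for all $f\in B_{X^*}$.

The next lemma combines the distortion theorem of R.~C.~James \cite{Ja} with a result of H.~P.~Rosenthal \cite{R1}. We include the short argument.

\begin{lemma}\label{james}
Let $(w_\gamma)_{\gamma\in\Gamma}$ be an infinite family in $X$ such that
\[
\inf_\gamma\|w_\gamma\|>0\qquad\text{and}\qquad\sup_{f\in B_{X^*}}\sum_\gamma|f(w_\gamma)|<\infty.
\]
Then, for every $M>1$, $X$ has an $M$-system of cardinality $|\Gamma|$.
\end{lemma}

\begin{proof}
For $S\subset\Gamma$ with $|S|<|\Gamma|$, let $W_S$ be the set of finite sums $\sum_{\gamma\notin S}a_\gamma w_\gamma$ with all $|a_\gamma|\leq1$, and let $\rho_S=\sup\{\|w\|:w\in W_S\}$. By the hypotheses, $\rho=\inf_S\rho_S$ is positive and finite. Fix $0<\delta<1/3$ and a set $S$ with $\rho_S<(1+\delta)\rho$.

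By recursion on $\xi<|\Gamma|$, choose $y_\xi\in W_S$ with $\|y_\xi\|>(1-\delta)\rho$, given by sums over pairwise disjoint finite sets of indices. This is possible because at each step fewer than $|\Gamma|$ indices have to be avoided.

Let $y=\sum_\xi a_\xi y_\xi$ be a finite sum with $\max_\xi|a_\xi|=|a_\eta|=1$. Both $y$ and $2a_\eta y_\eta-y$ belong to $W_S$. Therefore
\[
(1-3\delta)\rho\leq2\|y_\eta\|-\|2a_\eta y_\eta-y\|\leq\|y\|\leq(1+\delta)\rho.
\]
For small $\delta$, the vectors $y_\xi/((1-3\delta)\rho)$ form an $M$-system.
\end{proof}

\section{Truncation of normalized sequences}

In this section and the next, $X$ has an injective product with constant $C$. We may assume that $C\geq2$, and we set
\[
t=\frac1{2C^2}.
\]

\begin{notation}
A \emph{weight} is a finitely supported sequence $a=(a_i)_{i\in\N}$ of nonnegative numbers. For $E\subset\N$ we write $a(E)=\sum_{i\in E}a_i$, and $a1_E$ is the restriction of $a$ to $E$. For a normalized sequence $\x=(x_i)_{i\in\N}$ in $X$ we define
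\[
|a|_\x=\sup_{f\in B_{X^*}}\sum_ia_i|f(x_i)|,\qquad
[a]_\x=\sup_{f\in B_{X^*}}a\big(\{i:|f(x_i)|\geq t\}\big).
\]
Both quantities are positively homogeneous and increasing in $a$, and both lie between $\max_ia_i$ and $a(\N)$. Also, $|a|_\x$ is the maximum of $\|\sum_i\theta_ia_ix_i\|$ over all scalars $\theta_i$ of modulus one.

For unit vectors $x,y\in X$ we set $x*y=xy/\|xy\|$.
\end{notation}

The quantity $[a]_\x$ ignores all values of a functional below the threshold $t$. Our aim is to find a normalized sequence whose upper estimates are governed by $[\,\cdot\,]_\x$ alone.

\begin{lemma}\label{product}
Let $(x_i)$ and $(y_i)$ be normalized sequences and let $z_i=x_i*y_i$. Then, for every weight $a$,
\[
|a|_\z\leq C\sup_{f,g\in B_{X^*}}\sum_ia_i|f(x_i)||g(y_i)|.
\]
\end{lemma}

\begin{proof}
For scalars $\theta_i$ of modulus one,
\[
\Big\|\sum_i\theta_ia_iz_i\Big\|\leq C\Big\|\sum_i\frac{\theta_ia_i}{\|x_iy_i\|}\,x_i\otimes y_i\Big\|_\varepsilon,
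\]
and $\|x_iy_i\|\geq1$ for every $i$.
\end{proof}

For a unit vector $x$ define $x^{[0]}=x$ and $x^{[r+1]}=x*x^{[r]}$. In the next lemma the length of the product grows along the sequence. As a result, a single sequence satisfies an estimate of every order $k$.

\begin{lemma}\label{powers}
Let $\x=(x_i)$ be a normalized sequence and let $y_i=x_i^{[i]}$. Then, for every $k\in\N$ and every weight $a$,
\[
|a|_\y\leq2C^k[a]_\x+(2C)^{-k}a(\N).
\]
\end{lemma}

\begin{proof}
Suppose first that $a_i=0$ for $i<k$. We claim that for $0\leq l\leq k$,
\[
|a|_\y\leq C^l\sup_{f_1,\ldots,f_l,g\in B_{X^*}}\sum_{i\geq k}a_i|f_1(x_i)\cdots f_l(x_i)|\,\big|g(x_i^{[i-l]})\big|.
\]
For $l=0$ this is the definition. To pass from $l<k$ to $l+1$, fix $f_1,\ldots,f_l$. Since $x_i^{[i-l]}=x_i*x_i^{[i-l-1]}$ for $i\geq k$, we may apply Lemma \ref{product} to the weight $(a_i|f_1(x_i)\cdots f_l(x_i)|)_i$. This proves the claim.

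Take $l=k$ and bound the last factor by $1$. The arithmetic--geometric mean inequality gives
\[
|a|_\y\leq C^k\sup_{f\in B_{X^*}}\sum_ia_i|f(x_i)|^k\leq C^k\big([a]_\x+t^ka(\N)\big),
\]
and $Ct=(2C)^{-1}$. For a general weight, the coordinates $i<k$ contribute at most a further $k\max_ia_i\leq C^k[a]_\x$.
\end{proof}

One more multiplication removes the error term.

\begin{proposition}\label{trunc}
For every normalized sequence $\x$ in $X$ there is a normalized sequence $\z$ in $X$ such that $|a|_\z\leq32C^3[a]_\x$ for every weight $a$.
\end{proposition}

\begin{proof}
Let $\y$ be as in Lemma \ref{powers} and put $s=(2C)^{-1}$. Fix a weight $a$ and $f\in B_{X^*}$. For $k\geq0$ let
\[
E_k=\{i:|f(y_i)|>2s^k\}.
\]
These sets increase with $k$, and $E_0=\emptyset$. For $k\geq1$, Lemma \ref{powers} applied to $a1_{E_k}$ gives
\[
2s^ka(E_k)\leq|a1_{E_k}|_\y\leq2C^k[a]_\x+s^ka(E_k).
\]
Hence $a(E_k)\leq2(C/s)^k[a]_\x$.

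If $f(y_i)\neq0$, then $i\in E_k\setminus E_{k-1}$ for some $k\geq1$, and in that case $|f(y_i)|\leq2s^{k-1}$. Since $sC=1/2$, we obtain
\[
\sum_ia_i|f(y_i)|^2\leq\sum_{k\geq1}4s^{2k-2}a(E_k)\leq8s^{-2}\sum_{k\geq1}(sC)^k[a]_\x=32C^2[a]_\x.
\]
Set $z_i=y_i*y_i$. The conclusion follows from Lemma \ref{product} and the Cauchy--Schwarz inequality.
\end{proof}

\section{Copies of $c_0$ in spaces with an injective product}

Fix a normalized sequence $\x=(x_i)$ in $X$. We shall show that, if $X$ does not contain $c_0$, the set of functionals appearing in Proposition \ref{trunc} can be made smaller again and again.

\begin{notation}
For $\Omega\subset B_{X^*}$, a weight $a$ and integers $0\leq n<n'$, let
\[
[a]_\Omega=\sup_{f\in\Omega}a\big(\{i:|f(x_i)|\geq t\}\big),\qquad
\Omega(n,n')=\Big\{f\in\Omega:\max_{n<i\leq n'}|f(x_i)|\geq t\Big\},
\]
with $[a]_\emptyset=0$. If $\Omega$ is weak$^*$ compact, then so is $\Omega(n,n')$.
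\end{notation}

\begin{definition}
A set $\Omega\subset B_{X^*}$ \emph{dominates beyond $n$} if there are $M>0$ and a normalized sequence $\z$ in $X$ such that $|a|_\z\leq M[a]_\Omega$ for every weight $a$ supported in $(n,\infty)$.
\end{definition}

Such a set is nonempty, since $|a|_\z>0$ for $a\neq0$. By Proposition \ref{trunc}, $B_{X^*}$ dominates beyond $0$.

\begin{lemma}\label{descent}
Assume that $X$ does not contain $c_0$ and that $\Omega$ dominates beyond $n$. Then there is $n'>n$ such that $\Omega(n,n')$ dominates beyond $n'$.
\end{lemma}

\begin{proof}
Let $M$ and $\z$ be as in the definition. We claim that there are $n'>n$ and $L>0$ such that
\begin{equation}\label{tail}
|a|_\z\leq\frac t2[a]_\Omega+L[a]_{\Omega(n,n')}
\end{equation}
for every weight $a$ supported in $(n',\infty)$.

If not, we can choose inductively integers $n<n_1<n_2<\cdots$ and weights $a^k$ supported in $(n_k,n_{k+1}]$ with
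\[
M[a^k]_\Omega\geq|a^k|_\z>\frac t2[a^k]_\Omega+2^kM[a^k]_{\Omega(n,n_k)}.
\]
In particular $[a^k]_\Omega>0$, and we may normalize so that $[a^k]_\Omega=1$. Then
\[
|a^k|_\z>\frac t2\qquad\text{and}\qquad[a^k]_{\Omega(n,n_k)}<2^{-k}.
\]

Let $f\in\Omega$ and $E=\{i:|f(x_i)|\geq t\}$. Suppose that $E$ meets the support of some $a^k$, and take the least such $k$. Then $f\in\Omega(n,n_l)$ for every $l>k$, so
\[
\sum_la^l(E)\leq1+\sum_{l>k}2^{-l}\leq2.
\]
It follows that $[a^1+\cdots+a^r]_\Omega\leq2$, and hence $|a^1+\cdots+a^r|_\z\leq2M$, for every $r$.

Choose scalars $\theta_i$ of modulus one such that each $w_k=\sum_i\theta_ia^k_iz_i$ has norm greater than $t/2$. For every $g\in B_{X^*}$ we have
\[
\sum_k|g(w_k)|\leq\sum_k\sum_ia_i^k|g(z_i)|\leq2M.
\]
By Lemma \ref{james}, $X$ contains $c_0$. This contradiction proves the claim.

Put $\Omega'=\Omega(n,n')$ and let $a$ be a weight supported in $(n',\infty)$. Let $g\in B_{X^*}$ and $E=\{i:|g(z_i)|\geq t\}$. Applying \eqref{tail} to $a1_E$ we get
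\[
t\,a(E)\leq|a1_E|_\z\leq\frac t2\,a(E)+L[a]_{\Omega'}.
\]
Taking the supremum over $g$ gives $[a]_\z\leq2Lt^{-1}[a]_{\Omega'}$. Now apply Proposition \ref{trunc} to the sequence $\z$. It yields a normalized sequence $\z'$, independent of $a$, such that
\[
|a|_{\z'}\leq32C^3[a]_\z\leq64C^3Lt^{-1}[a]_{\Omega'}.
\]
Thus $\Omega'$ dominates beyond $n'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Assume that $X$ does not contain $c_0$, and let $\x$ be any normalized sequence in $X$. Start with $\Omega_0=B_{X^*}$ and $n_0=0$. Lemma \ref{descent} gives $n_0<n_1<n_2<\cdots$ such that $\Omega_r=\Omega_{r-1}(n_{r-1},n_r)$ dominates beyond $n_r$ for every $r\geq1$. The sets $\Omega_r$ are nonempty, weak$^*$ compact and decreasing, so they have a common element $f$. Each interval $(n_{r-1},n_r]$ contains an index $i$ with $|f(x_i)|\geq t$. Hence $\x$ is not weakly null, and $X$ has the Schur property.
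\end{proof}

By duality we obtain a statement about projective tensor powers. For a Banach space $E$, let $E_k$ denote its $k$-fold projective tensor product.

\begin{corollary}
Suppose that $E^*$ fails the Schur property and that $E_n$ is isomorphic to a quotient of $E_m$ for some $1\leq m<n$. Then $E_m$ contains a complemented copy of $\ell_1$. In particular, if $E$ is reflexive and infinite dimensional, then $E\pp E$ is not isomorphic to a quotient of $E$.
\end{corollary}

\begin{proof}
Projective tensor products preserve surjections, so $E_{k+n-m}$ is isomorphic to a quotient of $E_k$ for all $k\geq m$. Also, $E_k$ is a quotient of $E_l$ whenever $k\leq l$. Hence $E_{2m}=E_m\pp E_m$ is isomorphic to a quotient of $E_m$, and $X=E_m^*$ contains $X\ei X$. As $X$ contains $E^*$, it fails the Schur property. By Theorem \ref{A} it contains $c_0$. Finally, a space whose dual contains $c_0$ has a complemented copy of $\ell_1$ \cite{BP}.
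\end{proof}

\section{The fourth dual of $X$}

It is standard that $c_0(\Gamma)^{(4)}$ contains $c_0(\beta\Gamma)$, where $\beta\Gamma$ is the set of ultrafilters on $\Gamma$. We need a form of this fact which preserves constants and inclusions. Recall that $|\beta\Gamma|=|\Gamma|$ for finite $\Gamma$, while $|\beta\Gamma|=2^{2^{|\Gamma|}}$ for infinite $\Gamma$ by Posp\'{\i}\v{s}il's theorem (see \cite{Je}).

\begin{lemma}\label{sharp}
Let $X$ be a Banach space and $M\geq1$. To every $M$-system $A$ in $X$ one can assign an $M$-system $A^\sharp$ in $X^{(4)}$ so that $|A^\sharp|=|\beta A|$, and $A^\sharp\subset A_1^\sharp$ whenever $A\subset A_1$.
\end{lemma}

\begin{proof}
For $B\subset A$ define $\sigma_B\in X^{**}$ by $\sigma_B(f)=\sum_{x\in B}f(x)$. If $B_1,\ldots,B_r$ are pairwise disjoint, then
\begin{equation}\label{disjoint}
\Big\|\sum_ia_i\sigma_{B_i}\Big\|\leq M\max_i|a_i|.
\end{equation}
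Thus for each $\phi\in X^{***}$ the function $\mu(B)=\phi(\sigma_B)$ is finitely additive, with bounded variation $|\mu|$.

Let $\U$ be an ultrafilter on $A$, directed by reverse inclusion. For $B'\subset B$ we have $|\mu(B)-\mu(B')|\leq|\mu|(B)-|\mu|(B')$, and the decreasing net $(|\mu|(B))_{B\in\U}$ converges. Therefore
\[
\tau_\U(\phi)=\lim_{B\in\U}\phi(\sigma_B)
\]
exists and defines an element of $X^{(4)}$. Set $A^\sharp=\{\tau_\U:\U\in\beta A\}$.

Distinct ultrafilters $\U_1,\ldots,\U_r$ have pairwise disjoint members, so \eqref{disjoint} gives $\|\sum_ia_i\tau_{\U_i}\|\leq M\max_i|a_i|$. For the lower estimate, use the Hahn--Banach theorem to find, for each $x\in A$, a functional $f_x\in B_{X^*}$ which equals $1$ at $x$ and $0$ on $A\setminus\{x\}$. Define $\phi_\U\in B_{X^{***}}$ by $\phi_\U(\xi)=\lim_{x\to\U}\xi(f_x)$ for $\xi\in X^{**}$. Then $\phi_\U(\sigma_B)$ is $1$ if $B\in\U$ and $0$ otherwise. Hence $\tau_{\U_j}(\phi_{\U_i})=\delta_{ij}$. This proves the lower estimate and shows that $\U\mapsto\tau_\U$ is injective.

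Finally, let $A\subset A_1$ and let $\U_1$ be the ultrafilter on $A_1$ generated by $\U$. The vector $\sigma_B$ depends only on $B$, and $\U$ is cofinal in $\U_1$. So $\tau_\U=\tau_{\U_1}\in A_1^\sharp$.
\end{proof}

\begin{proposition}\label{inacc}
Let $X$ be an infinite dimensional Banach space with an injective product, and assume that $X$ contains $X^{**}$. Then the least infinite cardinal $\kappa$ such that $X$ does not contain $c_0(\kappa)$ is strongly inaccessible.
\end{proposition}

\begin{proof}
We first check that $X$ fails the Schur property. For this we may regard $X$ as a real space. If it had the Schur property, it would contain $\ell_1$ by Rosenthal's theorem \cite{R2}. Then $X^{**}$, and hence $X$, would contain $\ell_1^{**}=\ell_\infty^*$. But $\ell_\infty^*$ contains $L_1[0,1]$, which fails the Schur property. By Theorem \ref{A}, $X$ contains $c_0$, so $\kappa$ is uncountable.

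Since $X$ contains $X^{**}$, it also contains $X^{(4)}$. If $\lambda<\kappa$ is infinite, Lemma \ref{sharp} shows that $X^{(4)}$ contains $c_0(2^\lambda)$. Hence $2^\lambda<\kappa$.

Suppose that $\kappa$ is singular, say $\kappa=\sum_{i<\mu}\lambda_i$ with $\mu$ and all $\lambda_i$ infinite and smaller than $\kappa$. By Lemma \ref{james}, $X$ has a $2$-system $\{e_i:i<\mu\}$ and $2$-systems $A_i$ with $|A_i|=\lambda_i$. Consider the products $e_iy$, indexed by the $\kappa$ pairs $(i,y)$ with $i<\mu$ and $y\in A_i$. Each has norm at least $1$. If $C$ is the constant of the product, then every finite sum with coefficients $|a_{i,y}|\leq1$ satisfies
\[
\Big\|\sum a_{i,y}\,e_iy\Big\|\leq C\sup_{f,g\in B_{X^*}}\sum_{i<\mu}|f(e_i)|\sum_{y\in A_i}|g(y)|\leq4C.
\]
By Lemma \ref{james}, $X$ contains $c_0(\kappa)$, a contradiction. So $\kappa$ is regular.
\end{proof}

When the constants can be taken close to $1$, the operation $A\mapsto A^\sharp$ can be iterated indefinitely, and no cardinal can stop the iteration.

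\begin{proposition}\label{cantor}
There is no Banach space $X$ such that $\K\oplus_\infty X^{(4)}$ admits an $M$-embedding into $X$ for every $M>1$.
\end{proposition}

\begin{proof}
Assume that $X$ is such a space. Put $M_n=1+1/n$ and choose, for each $n\in\N$, an $(M_n/M_{n+1})$-embedding $u_n:\K\oplus_\infty X^{(4)}\to X$.

Let $\mathcal P$ be the set of sequences $p=(A_n)_{n\in\N}$ in which each $A_n$ is an $M_n$-system in $X$, possibly empty. Order $\mathcal P$ by coordinatewise inclusion. The coordinatewise union of a chain in $\mathcal P$ again belongs to $\mathcal P$. Define $\Phi(p)=(A_n')_{n\in\N}$ by
\[
A_n'=u_n\Big(\{(1,0)\}\cup\big(\{0\}\times A_{n+1}^\sharp\big)\Big).
\]
By Lemma \ref{sharp}, $\Phi$ is an order preserving map of $\mathcal P$ into itself.

The set $\{p\in\mathcal P:p\leq\Phi(p)\}$ contains the sequence of empty sets, is closed under unions of chains, and is invariant under $\Phi$. By Zorn's lemma it has a maximal element $p=(A_n)$, and maximality forces $\Phi(p)=p$. Therefore
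\[
|A_n|=1+|\beta A_{n+1}|>|A_{n+1}|\qquad\text{for all }n\in\N.
\]
This is an infinite strictly decreasing sequence of cardinals, which is impossible.
\end{proof}

\section{Complemented copies of $\LL(X)$ in $X$}

We can now prove the results on spaces of operators stated in the introduction.

\begin{proof}[Proof of Theorem \ref{B}]
By Proposition \ref{ops}, $X$ has an injective product and contains $X^{**}$. Let $\kappa$ be the strongly inaccessible cardinal given by Proposition \ref{inacc}. For every infinite $\lambda<\kappa$ the space $X$ contains $c_0(\lambda)$. Hence $X^{**}$, and therefore $X$, contains $\ell_\infty(\lambda)$. Every Banach space of density at most $\lambda$ embeds into $\ell_\infty(\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Suppose that there is no such $D$, and let $N>1$. By Proposition \ref{ops}, both $X^{**}$ and $X\ei X$ admit $N$-embeddings into $X$. Consequently $X^{(4)}$ admits an $N^2$-embedding into $X$.

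By Theorem \ref{B}, $X$ contains $c_0$, so Lemma \ref{james} provides an $N$-embedding of $\ell_\infty^2$ into $X$. It follows that $X\oplus_\infty X=\ell_\infty^2\ei X$ admits an $N$-embedding into $X\ei X$, and hence an $N^2$-embedding into $X$.

Combining these maps, we get an $N^4$-embedding of $\K\oplus_\infty X^{(4)}$ into $X$. Since $N>1$ was arbitrary, this contradicts Proposition \ref{cantor}. The statement on the Banach--Mazur distance follows by taking $\A=\LL(X)$ and $v=u^{-1}$.
\end{proof}

\begin{remark}
The above arguments leave two questions open.
\begin{enumerate}
\item Is it consistent, relative to large cardinals, that some infinite dimensional $X$ is isomorphic to $\LL(X)$? The proof of Proposition \ref{cantor} needs a convergent product of embedding constants, so it does not apply to an arbitrary isomorphism.
\item Can $\LL(X)$ be isomorphic to an uncomplemented subspace of an infinite dimensional separable space $X$? The projection is used in Proposition \ref{ops} to embed $X^{**}$ into $X^*$.
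\end{enumerate}
\end{remark}

If ZFC is consistent, then so is ZFC together with the statement that there is no strongly inaccessible cardinal (see \cite{Je}). A space as in Theorem \ref{B} contains $\ell_\infty$ and has density at least $\kappa$. Since $\dim\LL(X)=(\dim X)^2$ in finite dimensions, we arrive at the following.

\begin{corollary}
Let $X$ be a Banach space with $\dim X>1$. Then $X$ is not linearly isometric to $\LL(X)$. Moreover, $X$ is isomorphic neither to $\LL(X)$ nor to the space of compact operators on $X$ in each of the following cases:
\begin{enumerate}
\item $X$ does not contain $\ell_\infty$, for example if $X$ is separable or reflexive;
\item the density of $X$ is smaller than every strongly inaccessible cardinal.
\end{enumerate}
In particular, it is relatively consistent with ZFC that the only Banach spaces satisfying $X\simeq\LL(X)$ are $\{0\}$ and the scalar field.
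\end{corollary}

\end{document}
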